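# Approximation schemes for clustering with outliers that violate no constraint

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized polynomial-time approximation scheme (PTAS) for $k$-means and $k$-median with outliers in doubling metrics and in minor-free graph metrics. It opens at most $k$ centers and discards at most $z$ points. The previous polynomial-time schemes for these classes exceed one of the two bounds, even for $k$-means in the Euclidean plane. The same algorithm is a PTAS for knapsack median in both classes, and for facility location with arbitrary opening costs in minor-free graphs, where only a quasi-polynomial scheme was known.

## 1. Introduction

In $k$-clustering with $z$ outliers, one opens at most $k$ centers and discards at most $z$ clients. The goal is to minimize the sum of the $p$-th powers of the distances from the other clients to the centers. The case $p=1$ is $k$-median and $p=2$ is $k$-means. Both $k$ and $z$ are part of the input.

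### Previous results

Without outliers, local search is a PTAS in doubling metrics (Friggstad, Rezapour and Salavatipour [14]) and in minor-free metrics (Cohen-Addad, Klein and Mathieu [6]). To our knowledge, the best results for the problems treated here are the following.

**Outliers.**

- Friggstad, Khodamoradi, Rezapour and Salavatipour [13] obtain cost $(1+\varepsilon)\mathrm{OPT}$ in doubling and minor-free metrics, using $(1+\varepsilon)k$ centers. They also show that multi-swap local search with $k$ centers has unbounded ratio, even in Euclidean space.
- Cohen-Addad, Feldmann and Saulpic [5, §5.2] keep $k$ centers in doubling metrics, but discard $(1+\mathcal O(\varepsilon))z$ clients. They note that they do not manage to respect both bounds.
- With both bounds respected, the known ratios are those for general metrics: $53.002+\varepsilon$ for $k$-means [20] and $6.994+\varepsilon$ for $k$-median [17]. The exception is low-dimensional Euclidean $k$-median, where the dissection of [1] applies. That method does not handle squared distances.

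**Knapsack median.** Here the bound $k$ is replaced by a budget on the total weight of the centers. The ratio known in general metrics is $6.387+\varepsilon$ [17].

**Facility location with arbitrary opening costs.** PTASs are known in planar graphs [8] and doubling metrics [5]. For minor-free graphs, Cohen-Addad, Le, Pilipczuk and Pilipczuk [7] give a quasi-polynomial scheme and leave a PTAS open.

### What is new

We treat one problem that contains all of these. The input consists of:

- clients $C$ and facilities $F$, with a metric $d$ on $V=C\sqcup F$ (distinct points may be at distance zero);
- opening costs $f:F\to\mathbb Q_{\ge0}$ and weights $b:F\to\mathbb Z_{\ge0}$;
- nonnegative integers $k,\lambda,Z$.

Numbers are given in binary, and $n=|V|$. A *solution* $(S,J,\varphi)$ opens $S\subseteq F$ with $|S|\le k$ and serves $J\subseteq C$ by a map $\varphi:J\to S$. Its *cost* and its *use* are
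$$f(S)+\sum_{j\in J}d(j,\varphi(j))^p\qquad\text{and}\qquad b(S)+\lambda|C\setminus J|.$$
It is *feasible* if its use is at most $Z$.

**Theorem 1.** Fix integers $p,h\ge1$ and a real $\varepsilon>0$. Suppose that $d$ has doubling dimension at most $h$, or is induced by shortest paths in a given edge-weighted $K_h$-minor-free graph. There is a randomized polynomial-time algorithm that, on every feasible instance, returns with probability at least $1-2^{-n}$ a feasible solution of cost at most $(1+\varepsilon)\mathrm{OPT}$.

**Corollary 2.** In these metrics, the following problems have randomized PTASs that violate no constraint:

1. $k$-median and $k$-means with outliers ($f=b=0$, $\lambda=1$, $Z=z$);
2. knapsack median and knapsack means ($f=0$, $k=n$, $\lambda=Z+1$);
3. facility location with arbitrary opening costs, with or without outliers and a bound on the number of facilities ($b=0$, $\lambda=1$, $Z=z$).

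Item 1 also holds in Euclidean space of fixed dimension when centers may be placed anywhere.

The degree of the polynomial depends on $p,h,\varepsilon$, and we do not optimize it.

### Method

We start from the idea that Chaplick, De, Ravsky and Spoerhase [4] used for geometric maximum coverage. A separator breaks the exchange between the current solution and the optimum into manageable parts, but it upsets a hard cardinality constraint. They restore the constraint exactly by grouping the exchange into balanced parts and settling the remaining imbalance with a greedy prefix.

We do this for two hard constraints. Since swaps of constant size cannot succeed [13], we search a much larger neighborhood by dynamic programming over a random tree. The tree represents the optimum except on a small random set of centers, which acts as the separator. There we keep the current solution.

Grouping centers into pairs preserves their number. For the second constraint we prove a dichotomy: either a greedy prefix of further exchanges restores it exactly, or the excess use halves. We can therefore start from a solution that serves nobody and iterate.

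Several other ideas are borrowed. Keeping current centers where a decomposition cuts badly comes from [5]. Skipping a random set of scales is as in [8]. The pairing of centers follows [18, 14], and the preprocessing adapts the sparse instances of [21, 20]. Lemma 4 is a Ramsey-type statement in the sense of [12].

## 2. Conventions and cited results

By scaling, all nonzero distances and opening costs are at least $1$. We write $B(v,r)$ for the closed ball in $V$ and put $d(v,\emptyset)=\infty$. In the graph case, $G$ is the input graph with its zero-length edges contracted. A tree node counts as its own ancestor. We use two known results.

**Padded partitions** ([16] for doubling metrics, [19, 10] for minor-free metrics). For each $\delta>0$ there is $D=D(h,\delta)\ge1$ with the following property. For any $r>0$, one can sample in polynomial time a partition of $V$ into parts of diameter at most $Dr$, such that each ball $B(v,r)$ lies in one part with probability at least $1-\delta$.

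**Buffered cop decompositions** ([3], with (C3) from [11]; both are restated in [2, §2]). Given a $K_h$-minor-free graph $G$ and $\sigma>0$, one can compute in polynomial time a partition of $V(G)$ into *supernodes*, arranged in a rooted tree, with the properties below. Here $\operatorname{dom}(\eta)$ is the subgraph induced by $\eta$ and its descendants.

- **(C1)** Each supernode $\eta$ contains a *skeleton*, which is a union of at most $h$ shortest paths of $\operatorname{dom}(\eta)$ starting at a common vertex $x_\eta$. Every vertex of $\eta$ is within distance $\sigma$ of the skeleton in $G[\eta]$.
- **(C2)** The *bag* of $\eta$, consisting of $\eta$ and its ancestors adjacent to it in $G$, has at most $h$ supernodes. The bags form a tree decomposition of $G$.
- **(C3)** For each $r$, a supernode $\eta$ has at most $c_0(h,r/\sigma)$ ancestors $\zeta$ with $d_{\operatorname{dom}(\zeta)}(\eta,\zeta)\le r$.

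By (C2), every edge leaving $\operatorname{dom}(\eta)$ ends in a proper ancestor of $\eta$ that belongs to its bag. In particular, a path lies in the domain of the highest supernode that it meets.

## 3. A tree for one distance scale

The first lemma is a layering argument in the style of Dvořák and Sereni [9].

**Lemma 3.** Consider a digraph on nodes of a rooted tree in which every arc goes to a proper ancestor. Suppose that out-degrees are at most $c$, and that any two out-neighbors of a node are joined by an arc. For each integer $m\ge2$, one can randomly delete nodes, each with probability at most $c/m$, so that every surviving directed path has at most $m^c$ nodes.

*Proof.* We use induction on $c$. The case $c=0$ is trivial. Put the nodes without out-neighbors in layer $0$. Put every other node one layer after its highest out-neighbor.

Every arc $u\to v$ lowers the layer by $0$ or $1$. To see this, let $t$ be the highest out-neighbor of $u$. Either $v=t$, or $v\to t$ is an arc and the claim follows by induction from the root downwards.

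Each layer induces a digraph that satisfies the hypotheses with $c-1$. Apply the induction hypothesis within each layer. Also delete all layers in one uniformly random residue class modulo $m$. A surviving path meets fewer than $m$ layers, each in a subpath of at most $m^{c-1}$ nodes. ∎

A *hub tree* is a rooted tree with leaf set $V$ in which each internal node carries a set of *portals*. Portals are points of $V$ or vertices of $G$.

**Lemma 4.** For all $\delta,\kappa>0$ there is $c=c(h,\delta,\kappa)$ such that, for any $r>0$, one can sample in polynomial time a hub tree with two properties.

1. Every root-to-leaf path carries at most $c$ portals.
2. Each $s\in V$ is *good* with probability at least $1-\delta$. This means that for every $v\in B(s,r)$, some common ancestor of $s$ and $v$ has a portal $q$ with $d(s,q)+d(q,v)\le d(s,v)+\kappa r$.

*Proof.* In a doubling metric, let the children of the root be the parts of a padded partition, with their points as leaves. Give each part a $(\kappa r/2)$-net as its portals.

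In the minor-free case, take a buffered cop decomposition with $\sigma=\kappa r/4$. Draw an arc $\eta\to\zeta$ if $\zeta$ is a proper ancestor of $\eta$ and
$$d_{\operatorname{dom}(\zeta)}(\operatorname{dom}(\eta),\zeta)\le r.$$
A path witnessing this arc passes through a supernode in the bag of $\eta$. So by (C2) and (C3), out-degrees are at most $c_1=hc_0$. If $\eta\to\zeta$ and $\eta\to\zeta'$ with $\zeta'$ above $\zeta$, then $\zeta\to\zeta'$, because $\operatorname{dom}(\eta)\subseteq\operatorname{dom}(\zeta)$. Apply Lemma 3 with a constant $m$ chosen below, and put $c_2=m^{c_1}$.

*Chains.* Form a forest on the surviving supernodes, in which the parent of a survivor is its lowest surviving out-neighbor. Out-neighbors are pairwise adjacent, so by induction all surviving out-neighbors of a survivor are its forest ancestors.

For a point $v$ in supernode $\eta$, let $N(v)$ consist of $\eta$ and its out-neighbors. The *chain* of $v$ is the forest path from a root to the lowest surviving member of $N(v)$. It is empty if no member survives. The chain has at most $c_2$ members, and it contains every surviving member of $N(v)$.

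*The tree.* Let $\Lambda$ be a large constant multiple of $r$, and choose $\xi$ uniformly from $\{0,r,\dots,\Lambda-r\}$. For $v$ in $\operatorname{dom}(\zeta)$ put
$$\psi_\zeta(v)=d_{\operatorname{dom}(\zeta)}(x_\zeta,v)+\xi,\qquad \ell_\zeta(v)=\lfloor\psi_\zeta(v)/\Lambda\rfloor,$$
allowing the value $\infty$. The *word* of $v$ lists the pairs $(\zeta,\ell_\zeta(v))$ along its chain, from the top. The hub tree is the prefix tree of these words, with each $v\in V$ attached as a leaf to its word.

Consider a node whose last letter is $(\zeta,\ell)$ with $\ell$ finite. On each skeleton path of $\zeta$, the vertices with $\psi_\zeta\in[\ell\Lambda-\sigma,(\ell+1)\Lambda+\sigma]$ form a subpath of length at most $\Lambda+2\sigma$. Take a $\sigma$-net of each such subpath as the portals of the node. Property 1 holds with $c=c_2h(\Lambda/\sigma+3)$.

*Good points.* Suppose that all of $N(s)$ survives, and that $\psi_\zeta(s)$ is more than $r$ away from every multiple of $\Lambda$ for each $\zeta$ in the chain of $s$. This fails with probability at most $(c_1+1)c_1/m+3c_2r/\Lambda$. Choose $m$, and then $\Lambda$, to make this at most $\delta$.

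Let $v\in B(s,r)$. Take a shortest $s$–$v$ path, and let $\zeta$ be the highest supernode that it meets. The path lies in $\operatorname{dom}(\zeta)$, so $\zeta\in N(s)\cap N(v)$. Hence the chains of $s$ and $v$ agree down to $\zeta$. The path also lies in the domain of every earlier member of these chains, so the labels agree down to $\zeta$ as well. Thus $s$ and $v$ have a common ancestor whose last letter is $(\zeta,\ell_\zeta(s))$.

A vertex of the path in $\zeta$ also has label $\ell_\zeta(s)$. By (C1), it is within $2\sigma$ of a portal of that ancestor. The detour through this portal is at most $4\sigma=\kappa r$. ∎

## 4. A tree for all scales

Let $T$ be a rooted tree with leaf set $V$, and let $\tau$ be a partial map from $V$ to $V$. A target $s$ *passes through* a node $t$ if $t$ lies on the tree path from $s$ to some $v$ with $\tau(v)=s$. The *congestion* of $\tau$ is the largest number of distinct targets passing through one node.

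Fix $0<\theta\le1/100$. A family of pairs $(s,r)$, each consisting of a point and a radius, is *separated* if
$$d(s,s')\ge\tfrac\theta2\min(r,r')$$
for any two of its pairs $(s,r),(s',r')$ with $s\ne s'$. All radii of pairs below lie between $1$ and $r_{\max}=(3/\theta)\max(1,\operatorname{diam}V)$.

**Lemma 5 (routing).** For each $\delta>0$ there is $w=w(h,\theta,\delta)$ with the following property. One can sample in polynomial time a tree $T$, together with a polynomial-time test that declares pairs *safe* or *unsafe*. Each fixed pair is safe with probability at least $1-\delta$.

Moreover, let $\mathcal S$ be any finite family of safe pairs, and let $S$ be its set of points. Then there is a partial map $\tau$ from $V$ to $S$, of congestion at most $w$, such that for all $(s,r)\in\mathcal S$ and $v\in B(s,r)$:

- **(a)** $d(v,\tau(v))\le d(v,s)+\theta r$;
- **(b)** if $\mathcal S$ is separated, then $d(v,\tau(v))\le(1+\theta)d(v,s)$.

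*Proof.* **Scales.** Let $D=D(h,\delta/3)$ and $K=34/\theta^2$. Fix an integer $M\ge2$ with $M\ge3(\log_2(4KD)+1)/\delta$. Choose $\xi$ uniformly from $\{0,\dots,M-1\}$, and put
$$r_i=\frac{2^{iM-\xi}}{2KD},\qquad \Delta_i=2Dr_i.$$
We use the indices $i\ge0$ up to the first with $r_i\ge2r_{\max}$. There are polynomially many.

A radius $r$ has *level* $i\ge1$ if $K\Delta_{i-1}\le r\le r_i/2$. Since $K\Delta_0\le1$, it has no level only if $r_i/2<r<2KDr_i$ for some $i$. This has probability at most $\delta/3$.

**The tree.** We define nested partitions of $V$ into *cells*. Each cell receives a representative point when it is created. The cells of level $0$ are singletons.

At level $i\ge1$, sample a fresh padded partition for radius $r_i$. Merge the level-$(i-1)$ cells whose representatives lie in the same part. By induction, level-$i$ cells have diameter at most $Dr_i+2\Delta_{i-1}\le\Delta_i$.

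Also sample a fresh hub tree for radius $r_i$, with additive error $\Delta_{i-1}$ and failure probability $\delta/3$. The ratio $\Delta_{i-1}/r_i$ is constant, so Lemma 4 gives one constant $c$ for all levels.

The *block* of a level-$i$ cell is a copy of this hub tree, restricted to the paths from the root to the representatives of the child cells. Identify each leaf of the block with the root of the corresponding child's block, or with the point itself if $i=1$. Joining the top blocks under a new root gives $T$.

**Safety.** The pair $(s,r)$ is safe if $r$ has a level $i$, and the representative $y$ of the level-$(i-1)$ cell of $s$ satisfies two conditions:

- $B(y,r_i)$ lies in one part of the level-$i$ padded partition;
- $y$ is good in the level-$i$ hub tree.

The point $y$ depends only on $\xi$ and the lower levels. So the pair is safe with probability at least $1-\delta$.

**The map.** Give each $s\in S$ the largest level of its pairs, and order $S$ by decreasing level. The *leader* of a level-$m$ cell is its first element of $S$, provided that this element has level greater than $m$. A leader of a cell also leads every lower cell that contains it.

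Let $t$ be a non-leaf node in the block of a cell $Y$. For each of its portals $q$, the node $t$ *offers* the point nearest to $q$ among the leaders of the child cells of $Y$ below $t$, if there is one.

Define $e(X)$ from the top down, leaving it undefined for top cells. If $X$ is a child cell of $Y$, its candidates are $e(Y)$ and the points offered by the ancestors of $X$ in the block of $Y$. Let $e(X)$ be the candidate nearest to the representative of $X$, if there is one. Put $\tau(v)=e(\{v\})$.

**Congestion.** Let $s=\tau(v)$. Then $s$ was offered by a common ancestor $t'$ of $v$ and $s$, in the block of some cell $Y'$. Also $s=e(X)$ for every cell $X\ni v$ below $Y'$.

Let $t$ be an internal node on the $v$–$s$ path, say a non-leaf node of the block of $Y$. Then $t'$ is an ancestor of $t$. If $Y=Y'$, there are at most $c$ possibilities for $s$. Otherwise $Y$ lies below $Y'$ and contains $v$ or $s$. In the first case $s=e(Y)$, and in the second $s$ is the leader of $Y$. At most two targets pass through a leaf. So $w=c+2$ suffices.

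**Distances.** Let $(s,r)\in\mathcal S$ have level $i$, and let $v\in B(s,r)$. Write $X_m$ for the level-$m$ cell of $v$. Let $x$ and $y$ represent the level-$(i-1)$ cells of $v$ and $s$.

We have $d(x,y)\le r+2\Delta_{i-1}\le r_i$. By safety, the two cells have the same parent. They also have a common ancestor in its block with a portal $q$ such that $d(x,q)+d(q,y)\le d(x,y)+\Delta_{i-1}$. The cell of $s$ has a leader, so the point offered for $q$ is within $d(q,y)+\Delta_{i-1}$ of $q$. Therefore
$$d(v,e(X_{i-1}))\le d(x,y)+3\Delta_{i-1}\le d(v,s)+5\Delta_{i-1}.\tag{1}$$
For $m<i-1$, the point $e(X_{m+1})$ is a candidate for $X_m$, so
$$d(v,e(X_m))\le d(v,e(X_{m+1}))+2\Delta_m.\tag{2}$$
Since $\sum_{m'<m}2\Delta_{m'}\le\Delta_m$, we get $d(v,\tau(v))\le d(v,s)+6\Delta_{i-1}\le d(v,s)+6r/K$. This proves (a).

For (b), assume $\tau(v)\ne s$. Let $m\le i-1$ be largest with $s':=e(X_m)\ne s$. By (1) and (2),
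$$d(v,s')\le d(v,s)+5\Delta_m,\qquad d(v,\tau(v))\le d(v,s)+6\Delta_m.$$
Both $s$ and $s'$ have level greater than $m$, so both occur in pairs of radius at least $K\Delta_m$. Separation gives
$$17\Delta_m/\theta\le d(s,s')\le2d(v,s)+5\Delta_m.$$
Hence $6\Delta_m\le\theta\,d(v,s)$, which proves (b). ∎

The next lemma lets us describe each center by a single pair.

**Lemma 6.** For nonempty $S\subseteq F$, one can compute radii $r_s\in\{0\}\cup[1,r_{\max}]$ and a map $\alpha:C\to S$ such that $\{(s,r_s):r_s>0\}$ is separated, and every client $j$ satisfies
$$r_{\alpha(j)}>0,\qquad d(j,\alpha(j))\le\min\{r_{\alpha(j)},\,(1+\theta)d(j,S)\}.$$

*Proof.* Order $S$ by farthest-first traversal [15]. Let $\ell(s)$ be the distance from $s$ to its predecessors, with $\ell=\max(1,\operatorname{diam}V)$ for the first point. Put $r_s=2\ell(s)/\theta$. Separation is immediate.

Let $\alpha(j)$ be the first point within distance $(1+\theta)d(j,S)$ of $j$. If it is the first point of the order, we are done. Otherwise, a center nearest to $j$ is more than $\theta d(j,S)$ away from every predecessor of $\alpha(j)$. The farthest-first rule then gives $\ell(\alpha(j))>\theta d(j,S)$, which proves the claim. ∎

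## 5. Preprocessing and the dynamic program

From now on, $\mathcal O(\cdot)$ hides constants that depend only on $p$. Let $\theta$ be sufficiently small in terms of $p$ and $\varepsilon$, and put
$$\mu=1+12\theta,\qquad \rho=\theta^{p+1},\qquad \delta=\frac{\rho}{80\cdot14^p}.$$

If the empty solution is feasible, it is optimal. Otherwise fix an optimum with centers $O\ne\emptyset$ and served clients $I^*\ne\emptyset$. Put $t_j=d(j,O)$. We may assume that $I^*$ consists of the $|I^*|$ clients with the smallest $t_j$.

By trying all values, we assume that $k=|O|$ and that we know the smallest power of two $U\ge\max(1,\mathrm{OPT})$.

Call a client $j$ *$t$-sparse* if
$$|C\cap B(j,\theta t)|\cdot t^p\le\rho U.$$
A $t$-sparse client is also $t'$-sparse for every $t'\le t$.

**Lemma 7.** One can list $n^{\mathcal O(1/\rho)}$ pairs $(S_0,W)$, with $S_0\subseteq F$ and $W\subseteq C$, such that the following holds for one of them. We have $S_0\subseteq O$, and there is $I\subseteq C$ with $|I|=|I^*|$ such that, writing
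$$I_0=\{j\in I:d(j,S_0)\le\mu t_j\},\qquad I_1=I\setminus I_0,$$

- **(N1)** $f(O)+\sum_{j\in I}t_j^p\le(1+\mathcal O(\theta))\mathrm{OPT}\le2U$.
- **(N2)** $W\cap I\subseteq I_0$. Every $j\in I\setminus W$ is $2t_j$-sparse. Every $j\in W\setminus I$ has $d(j,S_0)^p\le\rho U$.
- **(N3)** Every $o\in O\setminus S_0$ has $f(o)\le\rho U$ and $\sum_{j\in I_1:\ d(j,o)\le\mu t_j}d(j,o)^p\le\rho U$.

*Proof.* We use $|t_j-t_{j'}|\le d(j,j')$ throughout. Let $R=\max_{j\in I^*}t_j$ and $M=\lceil4^p/\rho\rceil$.

Call $j\in I^*$ *dense* if it is not $2t_j$-sparse. Choose a maximal set of dense clients whose balls $B_j=C\cap B(j,2\theta t_j)$ are disjoint. Every dense client then lies in one of the enlarged balls $B_j^+=C\cap B(j,5\theta t_j)$.

Call a chosen ball *interior* if it is contained in $I^*$, and *boundary* otherwise. An interior ball contributes at least $|B_j|(t_j/2)^p>\rho U/4^p$ to OPT, so there are fewer than $M$ of them. A boundary ball has $(1+2\theta)t_j\ge R$, so every $v\in B_j^+$ has $t_v\ge(1-7\theta)R$.

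Keep all interior balls. If there are at most $M$ boundary balls, keep them too, and let $I=I^*$.

Otherwise keep exactly $M$ boundary balls. Together they contain more than $M\rho U/(2R)^p\ge U/(R/2)^p$ clients. The set $I'=\{v\in I^*:t_v\ge(1-7\theta)R\}$ has at most $U/(R/2)^p$ members. Form $I$ by replacing $I'$ with equally many clients from the kept boundary balls. None of these lies in $I^*\setminus I'$, and each has $t_v\le(1+2\theta)R$. So (N1) holds.

Let $W_0$ be the union of the enlarged kept balls. In either case, every $j\in I\setminus W_0$ is $2t_j$-sparse.

For each kept ball $B_j$, put a center of $O$ nearest to $j$ into $S_0$. Then every $v\in W_0$ has $d(v,S_0)\le\frac{1+5\theta}{1-5\theta}t_v\le\mu t_v$. Next add all $o\in O$ with $f(o)>\rho U$.

Finally, while some $o$ violates the second part of (N3), add it to $S_0$. Each such step moves clients with $\sum t_j^p>\rho U/2^p$ from $I_1$ to $I_0$. Hence $|S_0|=\mathcal O(1/\rho)$.

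Let $W=\{j\in W_0: j\in I\text{ or }d(j,S_0)^p\le\rho U\}$. Then (N2) holds. The set $W$ is determined by $S_0$, by at most $2M$ balls, and by the $\mathcal O(1/\rho)$ clients of $W_0\cap I$ with $d(j,S_0)^p>\rho U$. There are at most $n^2$ distinct balls, so all possibilities can be listed. ∎

Fix this pair $(S_0,W)$. We will mark each served client of a solution as *regular* or *exceptional*.

*Rounded* costs are obtained by rounding each opening cost and each connection cost up to a multiple of $\rho U/n$. This adds at most $\rho U$ to any solution.

A marked solution $(S,J,\varphi)$ is *legal* if:

- **(L1)** $S_0\subseteq S$, $|S|\le k$, and the rounded cost is at most $3U$;
- **(L2)** each $s\in S\setminus S_0$ has $f(s)\le\rho U$, and its regular clients have total rounded cost at most $2\rho U$;
- **(L3)** each regular client $j$ is $d(j,\varphi(j))$-sparse, or satisfies $j\in W$ and $d(j,\varphi(j))\le d(j,S_0)$.

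A legal solution is *tame* if its exceptional clients have total rounded cost at most $2\rho U$. Neither notion requires feasibility.

Let $T$ be a tree from Lemma 5, and let $S_0\subseteq P\subseteq F$. A served client is *untracked* if it is assigned to $S_0$, or if it is exceptional and assigned to $P$. The other served clients are *tracked*. A solution *conforms* to $(T,P)$ if it opens all of $P$ and its assignment of the tracked clients has congestion at most
$$w^*=4w+\lceil3/\rho\rceil.$$

**Lemma 8.** Given $(T,P)$, one can compute in polynomial time a list of legal solutions with the following property. For every conforming legal solution, the list contains one with the same rounded cost, the same rounded exceptional cost, and no larger use.

*Proof.* Make $T$ binary by suppressing unary nodes and expanding nodes of high degree. This does not increase congestion. Let $V_t$ be the set of leaves below a node $t$. A state at $t$ records:

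- a set $H\subseteq F\setminus S_0$ of at most $w^*$ facilities;
- for each $s\in H$, the rounded cost $y_s\le2\rho U$ of its regular clients in $V_t$;
- the number of open facilities in $V_t$, at most $k$;
- the rounded cost and the rounded exceptional cost incurred in $V_t$, each at most $3U$.

There are polynomially many states. For each we store a partial solution on $V_t$ of minimum use.

A facility leaf must be opened if it lies in $P\cup H$. It may be opened only if its opening cost is allowed by (L2). A client leaf is discarded, or assigned as an untracked client, or assigned to a member of $H$, subject to (L3).

At a node $t$ with children $t_1,t_2$, we combine states with sets $H_1,H_2$ into a state with set $H$ whenever
$$(H\cup H_1\cup H_2)\cap V_{t_i}\subseteq H_i\quad(i=1,2),\qquad (H_1\cup H_2)\setminus V_t\subseteq H.$$
We add the counters, treating an absent $y_s$ as zero, and check all their bounds. We then forget $y_s$ for $s\notin H$.

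The two conditions ensure that every facility that serves a client is opened at its leaf. They also ensure that a forgotten facility receives no further tracked clients, so its check of (L2) is final. Hence all solutions at the root are legal.

Conversely, a conforming legal solution gives consistent states: at each node, let $H$ be the set of targets of tracked clients passing through it. Use is additive over the leaves, so the solutions stored at the root form the required list. ∎

## 6. The balanced exchange

The next lemma is our counterpart of the balancing and greedy-prefix steps of [4]. For numbers indexed by a set, we write $g(X)=\sum_{u\in X}g_u$, and likewise for $\beta$.

**Lemma 9 (balancing).** Let each element $u$ of a finite set $\mathcal U$ have values $\beta_u\in\mathbb R$ and $g_u\ge0$, with $\beta(\mathcal U)\le E$. Put $\beta^+=\sum_u\max(\beta_u,0)$. Suppose that $X_0\subseteq\mathcal U$ satisfies $\sum_{u\in X_0}\max(\beta_u,0)\le\theta\beta^+/2$. Then at least one of the following holds.

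1. Some $X\supseteq X_0$ has $\beta(X)\le0$ and $g(X)\le g(X_0)+\theta g(\mathcal U)+\max_u g_u$.
2. $E>0$ and $\beta(X_0)\le E/2$.

*Proof.* Let $\beta^-=\sum_u\max(-\beta_u,0)$, so that $\beta^+\le\beta^-+E$. If $\beta^-<E$, then $\beta(X_0)\le\theta E$, and 2 holds.

Otherwise $\beta^+\le2\beta^-$. Sort the elements with $\beta_u<0$ by increasing $g_u/|\beta_u|$. Let $Y$ be the shortest prefix with $\beta(Y)\le-\theta\beta^-$. By the ordering, $Y$ without its last element has $g$-value at most $\theta g(\mathcal U)$. Also $\beta(X_0\cup Y)\le\theta\beta^+/2-\theta\beta^-\le0$. So 1 holds with $X=X_0\cup Y$. ∎

Now let $(A,J,\varphi)$ be a tame solution. Its *excess* $E$ is its use minus the use of the optimum. Apply Lemma 6 to $A$ to get radii $r_a$ and a map $\alpha$. (If $A$ is empty, so is $J$, and these are not needed.) Sample $T$ by Lemma 5, and put
$$P=S_0\cup\{a\in A: r_a>0\text{ and }(a,r_a)\text{ is unsafe}\}.\tag{3}$$
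The algorithm can compute $P$.

**Proposition 10.** With probability at least $1/2$, one of the following holds.

- **(I)** Some feasible legal solution conforms to $(T,P)$ and has cost at most $\mathrm{OPT}+\mathcal O(\theta)U$.
- **(II)** $E>0$, and some tame solution conforms to $(T,P)$ and has excess at most $E/2$.

The rest of this section proves the proposition. Everything in Steps 1 and 2 is independent of $T$.

### Step 1: Exchange units

Put $A'=A\setminus S_0$ and $O'=O\setminus S_0$. We treat these sets as disjoint, making two formal copies of any common facility. If both copies are opened, merging them cannot increase cardinality, cost or use.

For $j\in J$, write $d_j=d(j,\varphi(j))$ and $\bar d_j=d(j,A)\le d_j$.

Apply Lemma 6 to $O'$, if it is nonempty, to get radii $r_o$ and a map $j\mapsto o(j)$. For $j\in I_1$ we have $d(j,O')=t_j$, and hence $d(j,o(j))\le(1+\theta)t_j$.

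**Matching.** For $o\in O'$, let $\nu(o)$ be a nearest center of $A$. Match each $a\in A'$ in the image of $\nu$ to its nearest preimage. Since $|A'|\le|O'|$, we can extend this to a matching that covers $A'$. Do so arbitrarily.

**Backups.** For $a\in A'$, let $o\in O$ be nearest to $a$, and put $D_a=d(a,o)$. Define a set $N_a$ as follows.

- If $o\in S_0$, let $N_a=\{o\}$.
- Otherwise, if $\nu(o)\in S_0$, let $N_a=\{\nu(o)\}$.
- Otherwise, let $N_a$ consist of $\nu(o)$ and its mate.

In the last two cases $d(o,\nu(o))\le D_a$. In the last case, the mate of $\nu(o)$ is also within $D_a$ of $\nu(o)$. So always $N_a\subseteq B(a,3D_a)$. Put $r'_a=\max(1,3D_a)$.

**Owners.** Call $a\in A$ *heavy* if $\sum_{j\in J:\ \alpha(j)=a}d_j^p>\rho U$. At most $3/\rho$ centers are heavy. The *owner* of $j\in J\setminus I$ is $\varphi(j)$ if $\alpha(j)$ is heavy, and $\alpha(j)$ otherwise.

**Units.** The set $\mathcal U$ of *units* consists of the matched pairs, the unmatched centers of $O'$, and the individual clients of $J\setminus I$ whose owner lies in $S_0$. For a unit $u$, define
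$$\begin{aligned}
\mathrm{Gain}(u)&=\{j\in J\setminus I:\ u=\{j\}\text{ or the owner of }j\text{ is in }u\},\\
\mathrm{Lose}(u)&=\{j\in I_1\setminus J:\ o(j)\in u\},\\
\mathrm{Move}(u)&=\{j\in I_1\cap J:\ o(j)\in u\}.
\end{aligned}$$

Start with centers $O$ and served clients $I$. To *switch* $u$, close $u\cap O'$, open $u\cap A'$, discard $\mathrm{Lose}(u)$, and serve $\mathrm{Gain}(u)$. Whichever units are switched, at most $k$ centers are open, and every $N_a$ contains an open center.

Switching $u$ changes the use by
$$\beta_u=b(u\cap A')-b(u\cap O')+\lambda|\mathrm{Lose}(u)|-\lambda|\mathrm{Gain}(u)|.$$
We will charge its cost to
$$g_u=f(u\cap A')+\sum_{j\in\mathrm{Gain}(u)}d_j^p+\sum_{j\in\mathrm{Move}(u)}\big(t_j^p+\bar d_j^{\,p}\big).$$
The Gain sets partition $J\setminus I$. The Lose sets are disjoint subsets of $I\setminus J$, and the Move sets are disjoint subsets of $I\cap J$. Using $|I|=|I^*|$, (L1) and (N1), we get
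$$\beta(\mathcal U)\le E,\qquad g(\mathcal U)\le5U.\tag{4}$$

### Step 2: Every unit is cheap

We claim that
$$g_u=\mathcal O(\theta)U\quad\text{for every }u\in\mathcal U.\tag{5}$$

Suppose first that $u$ is a single client $j\in J\setminus I$. Then $j$ is exceptional, or $d_j$-sparse, or lies in $W\setminus I$ with $d_j\le d(j,S_0)$. In each case $d_j^p\le2\rho U$.

For $a\in A'$ we have $f(a)\le\rho U$. The clients that $a$ owns through $\alpha$ contribute at most $\rho U$, since $a$ is then not heavy. Those it owns through $\varphi$ contribute at most $4\rho U$, by (L2) and tameness.

It remains to bound the sum over a nonempty set $\mathrm{Move}(u)$. Let $o$ be the center of $O'$ in $u$, and put $L=d(o,A)$. By (N3),
$$\sum_{j\in\mathrm{Move}(u)}t_j^p\le\sum_{j\in\mathrm{Move}(u)}d(j,o)^p\le\rho U.$$
Clients with $d(j,o)\ge\theta L/4$ have $\bar d_j\le(5/\theta)d(j,o)$. Their sum of $\bar d_j^{\,p}$ is therefore at most $(5/\theta)^p\rho U=5^p\theta U$.

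Call the other clients of $\mathrm{Move}(u)$ *near*. They satisfy $L/2\le\bar d_j\le2L$. If all of them are exceptional, they contribute at most $2\rho U$.

Otherwise let $j$ be a regular near client. Since $j\in I_1$, (N2) gives $j\notin W$. By (L3), $j$ is $d_j$-sparse, and hence $(L/2)$-sparse. The ball $B(j,\theta L/2)$ contains all near clients, so they contribute at most $4^p\rho U$. This proves (5).

### Step 3: Switching the separator gives a conforming solution

Call a unit *bad* if it contains

- a center $s$ with $r_s>0$ and $(s,r_s)$ unsafe, or
- a center $a\in A'$ with $(s,r'_a)$ unsafe for some $s\in N_a$.

At most four fixed pairs are involved, so each unit is bad with probability at most $4\delta$. Let $X_0$ be the set of bad units.

**Claim.** For every $X\supseteq X_0$, the solution obtained by switching $X$ has an assignment and a marking that conform to $(T,P)$ and satisfy (L2) and (L3). Its excess is at most $\beta(X)$, its exceptional cost is at most $14^pg(X)$, and its total cost is at most
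$$(1+\mathcal O(\theta))\mathrm{OPT}+14^pg(X).\tag{6}$$

*Proof.* All of $P$ is open, because $X\supseteq X_0$. The bound on the excess holds by the definition of $\beta$. The served clients are of four kinds. We mark the first two kinds regular and the last two exceptional.

*(i) Clients in $I_0$.* Assign each to a nearest center of $S_0$, at distance at most $\mu t_j$.

*(ii) Clients $j\in I_1$ with $o(j)$ open.* The open centers of $O'$ with positive radius give a separated family of safe pairs. Assign $j$ by the map of Lemma 5 for this family. The distance is at most $(1+\theta)^2t_j\le\mu t_j$, and the congestion is at most $w$.

Since $\mu\le2$, (L3) follows from (N2). Condition (L2) follows from (N3) and the bound $f(a)\le\rho U$ on $A'$.

*(iii) Clients $j\in\mathrm{Move}(u)$ with $u\in X$.* If $\alpha(j)\in P$, assign $j$ to $\alpha(j)$. Otherwise apply Lemma 5(b) to the family $\{(a,r_a):a\in A\setminus P,\ r_a>0\}$. This maps $j$ to some $a\in A'$ with $d(j,a)\le2\bar d_j$. If $a$ is open, assign $j$ to it.

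If $a$ is closed, its unit is not switched, so it is not bad. Hence all pairs in the family
$$\{(s,r'_a):\ a\in A'\text{ closed},\ s\in N_a\text{ open}\}$$
are safe. Lemma 5(a) gives a map $\tau'$ that sends each closed $a$ to an open center, with $d(a,\tau'(a))\le3D_a+\theta r'_a$. It follows that $d(a,\tau'(a))\le4D_a$. (If $D_a=0$, the distance is less than $1$ and hence zero.)

Assign $j$ to $\tau'(a)$. Since $D_a\le2\bar d_j+t_j$, its distance is at most $10\bar d_j+4t_j$. Its cost is at most $14^p(\bar d_j^{\,p}+t_j^p)$.

The tree path from $j$ to $\tau'(a)$ lies in the union of the paths from $j$ to $a$ and from $a$ to $\tau'(a)$. Each $a$ determines one final target. So the clients of this kind add congestion at most $2w$.

*(iv) Clients $j\in\mathrm{Gain}(u)$ with $u\in X$.* The owner of $j$ is open, and $d(j,\alpha(j))\le(1+\theta)d_j$.

If $\alpha(j)$ is heavy, assign $j$ to a fixed open center nearest to $\alpha(j)$. Since $\varphi(j)$ is open, the distance is at most $2d(j,\alpha(j))+d_j\le5d_j$. These clients use at most $3/\rho$ targets in total.

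Otherwise $\alpha(j)$ is open. If it lies in $P$, assign $j$ to it. If not, use Lemma 5(b) for the open centers of $A\setminus P$ with positive radius. The distance is at most $2d_j$, and the congestion is at most $w$.

Altogether, the tracked clients have congestion at most $4w+3/\rho\le w^*$. Kinds (iii) and (iv), together with the opened centers of $A'$, cost at most $14^pg(X)$. Everything else costs at most $f(O)+\mu^p\sum_{j\in I}t_j^p$. With (N1), this gives (6). ∎

### Step 4: Balancing

By (4) and Markov's inequality, with probability at least $1/2$ we have both
$$g(X_0)\le80\delta U=\frac{\rho U}{14^p}\qquad\text{and}\qquad\sum_{u\in X_0}\max(\beta_u,0)\le16\delta\beta^+\le\frac{\theta\beta^+}2.$$
Apply Lemma 9.

In its first case, switch the set $X$ that it provides. By (4) and (5), $g(X)=\mathcal O(\theta)U$. By (6), the cost is at most $\mathrm{OPT}+\mathcal O(\theta)U\le2U$, so (L1) holds. The excess is at most zero, so the solution is feasible. This is (I).

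In its second case, switch $X_0$. The cost is again at most $2U$. The exceptional cost is at most $\rho U$, and at most $2\rho U$ after rounding. So the solution is tame, and its excess is at most $E/2$. This is (II), and Proposition 10 is proved. ∎

## 7. The algorithm

Let $N=\lceil\log_2(b(F)+\lambda n+1)\rceil+1$. For every guess of $|O|\le k$, of $U$, and of $(S_0,W)$ with $|S_0|\le|O|$ and $f(S_0)\le U$, do the following.

1. Start with the solution that opens $S_0$ and serves no client. It is tame.
2. Repeat for $N$ rounds:
   - Sample $n+N$ independent trees by Lemma 5.
   - For each tree, compute $P$ by (3) from the current solution, and compute the list of Lemma 8.
   - Record every feasible solution in these lists.
   - Among the current solution and the tame solutions in the lists, choose one of minimum use as the new current solution.

Return the cheapest solution recorded.

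**Proof of Theorem 1.** The running time is polynomial, and only feasible solutions are recorded. Consider the correct guess. With probability at least $1-N2^{-(n+N)}\ge1-2^{-n}$, every round contains a tree for which (I) or (II) holds.

The excess of the current solution is an integer, and it is initially at most $b(F)+\lambda n$. By Lemma 8, each round in which (II) holds at least halves it. After $N-1$ such rounds it is at most zero, and then (II) is impossible.

So (I) holds in some round. By Lemma 8, that round records a feasible solution of cost at most $\mathrm{OPT}+\mathcal O(\theta)U$.

If $\mathrm{OPT}>0$, then $U\le2\,\mathrm{OPT}$, and the ratio is at most $1+\varepsilon$ for small $\theta$. If $\mathrm{OPT}=0$, then $U=1$, so the recorded cost is less than $1$ and hence zero. ∎

**Proof of Corollary 2.** Items 1–3 are special cases of Theorem 1.

For unrestricted Euclidean centers we use the standard discretization. Let $d_{\min}$ be the smallest nonzero distance between clients. Let $F$ contain the client locations. For each client $j$ and each radius $r=2^i\varepsilon d_{\min}\le2\operatorname{diam}C$ with $i\ge0$, add a grid of constant size that covers the Euclidean ball of radius $r$ around $j$ to within $\varepsilon r/2$.

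Optimal centers may be taken in the convex hull of $C$. Consider one at distance $x$ from its nearest client. If $x\le\varepsilon d_{\min}$, move it to that client. Otherwise move it by at most $\varepsilon x$ to a point of $F$. Every client's distance to it grows by a factor of at most $1+\mathcal O(\varepsilon)$.

To make distances rational, replace the Euclidean norm by a rational polyhedral norm within a factor $1+\varepsilon$ of it. The resulting metric has bounded doubling dimension, so Theorem 1 applies. ∎
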